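# The exact minimax risk of graphon estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao, Lu and Zhou determined, up to constant factors, the minimax risk of estimating the edge probabilities of a stochastic block model or a Hölder graphon. We sharpen both theorems to asymptotic equalities. With $k$ classes and $1\ll k\ll n$, the risk is asymptotic to $\frac{k^2}{4n^2}\Gamma(4n\log k/k^2)$, where $\Gamma$ is an explicit function with two branches. For smoothness $\alpha\ge1$, the risk is asymptotic to $\frac{\log n}{2\alpha n}$. For $\alpha<1$, it is asymptotic to the risk with known latent positions. The first two results extend to sparse graphs.

## 1. Results

We observe independent variables $A_e\sim\mathrm{Ber}(\theta_e)$, indexed by the unordered pairs $e=\{i,j\}\subset[n]$. Write $\|\theta\|^2=\sum_e\theta_e^2$. The loss is
$$\frac1{n^2}\sum_{i\ne j}(\hat\theta_{ij}-\theta_{ij})^2=\frac2{n^2}\|\hat\theta-\theta\|^2 .$$
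The sparsity $\rho\in(0,1]$ may depend on $n$. Put $v(\rho)=\max_{0\le p\le\rho}p(1-p)$, so that $v(1)=1/4$.

**Block models.** Let $R(n,k,\rho)$ be the minimax risk over $\theta_{ij}=Q_{z_iz_j}$, with $z\in[k]^n$ and symmetric $Q\in[0,\rho]^{k\times k}$.

**Smooth graphons.** Let $\mathcal F_\alpha(M)$ be the Hölder class of [1]. It consists of the symmetric $f:[0,1]^2\to[0,1]$ whose Hölder norm on the triangle below the diagonal is at most $M$. This norm is the largest sup norm of a derivative of order at most $\lfloor\alpha\rfloor$, plus the largest $(\alpha-\lfloor\alpha\rfloor)$-Hölder seminorm of a derivative of order $\lfloor\alpha\rfloor$. For $\theta_{ij}=\rho f(\xi_i,\xi_j)$, define:

- $R_\alpha$, the minimax risk over all $f\in\mathcal F_\alpha(M)$ and all $\xi\in[0,1]^n$ (equivalently, all laws of $\xi$);
- $R_\alpha^{\rm unif}$, the minimax risk over $f$ when the $\xi_i$ are unobserved and i.i.d. uniform;
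- $R_\alpha^{\rm known}$, the supremum over $\xi$ of the minimax risk over $f$ when $\xi$ is known.

The last two are at most $R_\alpha$.

### Previous results

For $\rho=1$, Gao, Lu and Zhou [1] proved
$$R(n,k,1)\asymp\frac{k^2}{n^2}+\frac{\log k}n,\qquad R_\alpha\asymp n^{-2\alpha/(1+\alpha)}+\frac{\log n}n .$$
Klopp, Tsybakov and Verzelen [2] proved
$$R(n,k,\rho)\asymp\min\Big\{\rho\Big(\frac{k^2}{n^2}+\frac{\log k}n\Big),\ \rho^2\Big\};$$
see also Gao, Lu, Ma and Zhou [3]. For sparse smooth graphons, the term $\log n/n$ becomes $\rho\log(n\rho)/n$ [2, 4]. The survey [5] covers this literature. All these results leave a constant factor undetermined, and I know of no earlier result that identifies it.

### New results

Let $\phi(u)=u-\log(1+u)$ for $u\ge0$. Let $u_*\approx3.9216$ be the positive solution of $(1+1/u)\log(1+u)=2$. Put
$$x_*=\phi(u_*)\approx2.3279,\qquad \lambda_*=1+1/u_*\approx1.2550,$$
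$$\Gamma(x)=\begin{cases}1+\lambda_*x,&0\le x\le x_*,\\ \phi^{-1}(x),&x\ge x_*.\end{cases}$$

**Theorem 1.** If $k\to\infty$ and $k^2+n\log k=o(n^2\rho)$, then
$$R(n,k,\rho)\sim v(\rho)\,\frac{k^2}{n^2}\,\Gamma\Big(\frac{4n\log k}{k^2}\Big).$$

The second hypothesis says exactly that $R=o(\rho^2)$, that is, that consistent estimation is possible. For $\rho=1$ it reduces to $k=o(n)$.

In the dense case, the risk is asymptotic to $\log k/n$ when $k^2\ll n\log k$, and to $k^2/(4n^2)$ when $k^2\gg n\log k$. In between, it is strictly larger than the sum of these two terms, by about 18% at $x_*$.

**Theorem 2.** Fix $\alpha,M>0$ and put $\bar\rho=\rho\min(1,M)$.

(a) If $n\rho\to\infty$ and $n\rho=o(n^\alpha\log^{1+\alpha}n)$, then
$$R_\alpha\sim R_\alpha^{\rm unif}\sim\frac{2v(\bar\rho)}\alpha\,\frac{\log(n\rho)}n .$$
The second condition is automatic for $\alpha\ge1$. In particular, for $\alpha\ge1$, $\rho=1$ and $M\ge1/2$,
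$$R_\alpha\sim\frac{\log n}{2\alpha n}.$$

(b) If $\alpha<1$ and $\rho=1$, then $R_\alpha\sim R_\alpha^{\rm known}$.

Thus smoothness beyond $\alpha=1$ does reduce the risk. A class whose derivatives of each order are uniformly bounded lies in some $\mathcal F_\alpha(M_\alpha)$ for every $\alpha$. Its minimax risk is therefore $o(\rho\log(n\rho)/n)$ when $n\rho\to\infty$. Xu [4] asked whether the Hölder rate remains optimal for analytic graphons. For uniformly analytic classes, the answer is no.

The theorems do not cover bounded $k$ or the boundaries of the stated regimes. Part (b) is an equivalence and gives no numerical constant. No claim is made about computational efficiency.

### Sources of ideas

Lemma 1 is an erasure-channel analogue of the I-MMSE relation [6], based on the area theorem [7]. Bounding risk by the chain rule for information follows [8]. Section 3 uses reverse hypercontractivity [9], in the spirit of [10], and a conditioning step related to pinning [11]. The lower bounds combine the nodes with fixed labels from [1] with the "all-or-nothing" phenomenon [12, 13]. Piecewise polynomial approximation of graphons appears in [4].

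### Preliminaries

We write $\bar\rho=\rho$ for block models, and $v=v(\bar\rho)\asymp\rho$ in both models. The number $\varepsilon\in(0,1/2)$ is fixed, and is sent to zero after $n\to\infty$. Constants may depend on $\varepsilon$ and other fixed parameters. Auxiliary letters are local to each section.

For Theorem 1, we pass to subsequences and assume
$$4n\log k/k^2\to x\in[0,\infty].$$

For $\lambda>1$ let $\psi(\lambda)=\max_{u\ge0}\{u-\lambda\phi(u)\}$. For $0<x<\infty$,
$$\Gamma(x)=\max_{\substack{0<t\le1,\ u>0\\ t\phi(u)\le x}}(1-t+tu)=\min_{\lambda>1}\big\{\lambda x+\max(1,\psi(\lambda))\big\}.\tag{1}$$
Indeed, every feasible $(t,u)$ satisfies $1-t+tu\le1-t+t\psi(\lambda)+\lambda x$. Also $\psi(1+1/u)=(1+1/u)\log(1+u)-1$, which increases in $u$ and equals $1$ at $u_*$. If $x\le x_*$, equality holds at $(t,u,\lambda)=(x/x_*,u_*,\lambda_*)$. Otherwise it holds at $t=1$, $u=\phi^{-1}(x)$, $\lambda=1+1/u$.

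## 2. An information inequality

Let $\omega$ denote the parameter, either $(z,Q)$ or $(f,\xi)$. Estimators with entries in $[0,1]$ form a compact convex set, on which the risk is continuous and convex. By the minimax theorem, the minimax risk is $2/n^2$ times the supremum of
$$m=\mathbb E\|\theta-\mathbb E[\theta\mid A]\|^2$$
over finitely supported priors on $\omega$. All our upper bounds on $m$ are uniform in the prior.

*Side information* is a finite-valued random variable that is conditionally independent of the observations given $\omega$. A *replica* is a draw from the posterior, conditionally independent of $\omega$. We write $H$ for entropy and $I$ for mutual information.

Let $A^t$ be obtained by keeping each entry of $A$ independently with probability $t$ and erasing the others. For an array $X$, let $X_{-e}$ omit the entry $e$, and put
$$\ell(X,W)=\sum_e\mathbb E\big(\theta_e-\mathbb E[\theta_e\mid X_{-e},W]\big)^2 .$$

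For $p,q\in[0,\bar\rho]$, the Bernoulli divergence satisfies $\mathrm{kl}(p\|q)\ge(p-q)^2/(2v)$, because its second derivative in $p$ is at least $1/v$. Suppose that $A_e$ is $\mathrm{Ber}(\theta_e)$ conditionally on $(\omega,F,W)$. Then
$$I(W;A_e\mid F)=\mathbb E\,\mathrm{kl}\big(\mathbb E[\theta_e\mid F,W]\,\big\|\,\mathbb E[\theta_e\mid F]\big).$$
By Pythagoras,
$$\mathbb E(\theta_e-\mathbb E[\theta_e\mid F])^2\le\mathbb E(\theta_e-\mathbb E[\theta_e\mid F,W])^2+2v\,I(W;A_e\mid F).\tag{2}$$

**Lemma 1.** For any side information $W$ and $0<s<1$,
$$m\le\ell(A^s,W)+\frac{2v}{1-s}H(W\mid A^s).$$

*Proof.* For $t\ge s$, summing (2) with $F=A^t_{-e}$ gives
$$m\le\ell(A^s,W)+2v\sum_eI(W;A_e\mid A^t_{-e}).$$
The entropy $H(W\mid A^t)$ is affine in the retention probability of each entry $e$, with slope $-I(W;A_e\mid A^t_{-e})$. So the last sum equals $-\frac d{dt}H(W\mid A^t)$. Integrate over $[s,1]$. ∎

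For block models, take $W=z$. A *block* is the set of pairs with a given unordered pair of labels. If $j$ other entries of the block of $e$ are observed, estimate $\theta_e$ by
$$\frac{\bar\rho/2+\text{the sum of these entries}}{j+1}.\tag{3}$$
Since $\bar\rho^2/4\le v$, the mean squared error is at most $v/(j+1)$. In a block of $r$ pairs, $j\sim\mathrm{Bin}(r-1,s)$ and $\mathbb E(j+1)^{-1}\le1/(rs)$. Hence $\ell(A^s,z)\le vk(k+1)/(2s)$. Optimizing $s$ in Lemma 1 gives, for all $n,k,\rho$,
$$R(n,k,\rho)\le\frac v{n^2}\Big(\sqrt{k(k+1)}+2\sqrt{n\log k}\Big)^2.\tag{4}$$
Since $\Gamma(0)=1$ and $\Gamma(x)\sim x$ at infinity, this proves the upper bound in Theorem 1 for $x\in\{0,\infty\}$.

## 3. The upper bound in Theorem 1 for $0<x<\infty$

Here $k^2\asymp n\log n$. We split the nodes into those whose labels the data nearly determine and those whose labels remain hidden. On pairs that meet a hidden node, we bound the risk from below by a prior variance and from above by an information bound. Comparing the two bounds produces the minimum in (1).

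### 3.1 Degraded observations

Let $Y=A^{1-\varepsilon}$. Construct $B$ from $Y$, independently over $e$. If $Y_e$ is not erased, set $B_e=Y_e$ with probability $1-\varepsilon$. In all other cases draw $B_e\sim\mathrm{Ber}(\bar\rho/2)$. Given $\omega$, the $B_e$ are independent Bernoulli variables with means
$$\vartheta_e=(1-\varepsilon)^2\theta_e+\big(1-(1-\varepsilon)^2\big)\bar\rho/2 .\tag{5}$$
So $\vartheta_{ij}=q_{z_iz_j}$ with $q_{ab}\in(0,\rho)$. Since $B_{-e}$ is generated from $Y_{-e}$, Lemma 1 gives, for any side information $V$,
$$m\le(1-\varepsilon)^{-4}\sum_e\mathbb E\big(\vartheta_e-\mathbb E[\vartheta_e\mid B_{-e},V]\big)^2+\frac{2v}\varepsilon H(V\mid Y).\tag{6}$$

We use the following case of the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen [9]. Let $\mu$ be a product probability measure on a finite space. Let the operator $\mathcal T$ resample each coordinate from its marginal, independently with probability $\gamma\in(0,1)$. Then, for $F\ge0$,
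$$\mathbb E_\mu\log\mathcal TF\ge\gamma^{-1}\log\mathbb E_\mu F^\gamma .$$

Take $\mu$ to be the law of $B$ given $\omega$, and $\gamma=\varepsilon/2$. We have $\mathbb P(B_e=b\mid Y_e)\ge\gamma\mu_e(b)$ for $b=0,1$. Thus the channel from $Y$ to $B$ is a channel with output law $\mu$, followed by this resampling. By Jensen's inequality, for $0\le F\le1$,
$$\mathbb E_\omega\big[-\log\mathbb E(F(B)\mid Y)\big]\le-\frac2\varepsilon\log\mathbb E_\omega F(B).\tag{7}$$

### 3.2 Separating the nodes

Consider pairs $(W,S)$, where $W$ is side information and $S\subset[n]$ is a function of $W$. Let $z'$ be the labels of a replica given $(B,W)$. Let $P$ and $P'$ be the orthogonal projections in $\mathbb R^{S^c}$ onto the vectors that are constant on the classes of $z$ and $z'$, respectively.

**Lemma 2.** There is a pair $(W,S)$ with
$$H(W,z_S\mid Y)=O(n\sqrt{\log n}),\qquad\mathbb E\operatorname{tr}(PP')=O(k/\log^3n).$$

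*Proof.* Put $L=\lceil\sqrt{\log n}\rceil$ and $h_a=|z^{-1}(a)\setminus S|$. Choose $(W,S)$ within $1$ of the infimum of
$$J=H(W,z_S\mid Y)+L\,\mathbb E|S^c|+\frac nk\,\mathbb E\#\{a:h_a>0\}.$$
A constant $W$ with $S=\emptyset$ has $J\le(L+1)n$, which proves the first claim. For the second claim we compare $(W,S)$ with two enlargements.

*Small classes.* Call $a$ small if $0<h_a\le h_0:=n/(k\log^2n)$, and let $N_0$ count the small classes. Add to $W$ the list of all $(i,z_i)$ with $i\notin S$ and $z_i$ small, and add these nodes to $S$. Coding the list with an end symbol shows that its entropy is at most $2(h_0\mathbb EN_0+1)\log n$. Near-minimality gives
$$\frac nk\,\mathbb EN_0\le1+2(h_0\mathbb EN_0+1)\log n .$$
Hence $\mathbb EN_0=o(1)$.

*Overlap with the replica.* Put $n_{ab}=\#\{i\notin S:z_i=a,\ z'_i=b\}$. Let $\tau(b)$ be the first $a$ that maximizes $n_{ab}$, and set
$$T=\{i\notin S:\tau(z_i')=z_i\},\qquad U=(\tau,T),\qquad\beta=\mathbb E|T|/n .$$
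By subadditivity and concavity of entropy, $H(U)\le k\log k+n\beta\log(e/\beta)$.

Draw $\tilde U=(\tilde\tau,\tilde T)$ from the conditional law $p(\cdot\mid\omega,W)$ of $U$, independently of the observations. Then $(W,\tilde U)$ is side information.

Given $(Y,W,\tilde U)$, guess $z_{\tilde T}$ by generating $B$, drawing $z'$, and outputting $\tilde\tau\circ z'$ on $\tilde T$. For fixed $(\omega,W,\tilde U)$, let $F(B)$ be the probability, given $B$, that this guess is correct. Then $\mathbb E_\omega F(B)\ge p(\tilde U\mid\omega,W)$. Entropy is at most cross-entropy, so (7) gives
$$H(z_{\tilde T}\mid Y,W,\tilde U)\le\mathbb E\big[-\log\mathbb E(F(B)\mid Y)\big]\le\frac2\varepsilon H(U\mid\omega,W)\le\frac2\varepsilon H(U).$$
Comparing $(W,S)$ with $((W,\tilde U),S\cup\tilde T)$ yields, with $C=1+2/\varepsilon$,
$$Ln\beta\le1+C\big(k\log k+n\beta\log(e/\beta)\big).$$
Either $C\log(e/\beta)\ge L/2$, or $\beta\le2(1+Ck\log k)/(Ln)$. In both cases $\beta=O(e^{-c\sqrt{\log n}})$.

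Finally, with $h_b'=\sum_an_{ab}$ and empty classes omitted,
$$\operatorname{tr}(PP')=\sum_{a,b}\frac{n_{ab}^2}{h_ah'_b}\le N_0+\frac1{h_0}\sum_b\max_an_{ab}=N_0+\frac{|T|}{h_0}.$$
The expectation is at most $o(1)+\beta k\log^2n$. ∎

Fix this pair $(W,S)$. Call a pair of nodes *visible* if both lie in $S$, and *hidden* otherwise. Define
$$\ell_h=\mathbb E\sum_{e\text{ hidden}}\big(\vartheta_e-\mathbb E[\vartheta_e\mid B_{-e},W]\big)^2 .$$
Let $j_{ab}$ and $r_{ab}$ be the numbers of visible and hidden pairs in block $\{a,b\}$.

### 3.3 The hidden risk dominates a prior variance

**Lemma 3.** There is a variable $D$ such that $(W,D)$ is side information, $H(D)=O(n)$, and $D$ determines all $j_{ab}$ and $r_{ab}$. Moreover, with $\sigma_{ab}^2=\operatorname{Var}(q_{ab}\mid D)$,
$$\mathbb E\sum_{a\le b}r_{ab}\sigma_{ab}^2\le(1+o(1))\ell_h+O(vn).\tag{8}$$

*Proof.* Let $X=(q_{z_iz_j})_{i\notin S,\,j\in[n]}$, including the entries with $i=j$. Draw $L$ independent replicas given $(B,W)$, with corresponding matrices $X_l$ and projections $P_l$. Then $PX=X$ and $P_lX_l=X_l$. Define
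$$|Z|_*^2=\sum_{i\notin S}\Big(\sum_{j\in S}Z_{ij}^2+\frac12\sum_{j\notin S}Z_{ij}^2\Big).$$
This norm counts each hidden pair once, and left multiplication by $P$ contracts it. Let $\bar X=L^{-1}\sum_lX_l$. The truth and the replicas are i.i.d. given $(B,W)$, so
$$\mathbb E|X-\bar X|_*^2\le(1+1/L)\ell_h+n\rho^2,\qquad\mathbb E\|X-X_l\|_F^2\le4\ell_h+n\rho^2 .$$

Let $\Pi_l$ be the spectral projection of $K_l=P_lPP_l$ onto its eigenvalues above $1/L$. Its rank is at most $L\operatorname{tr}(PP_l)$, and $K_l(I-\Pi_l)\preceq(I-K_l)/(L-1)$. Therefore
$$\|P(I-\Pi_l)X_l\|_F^2\le\frac{\|(I-P)X_l\|_F^2}{L-1}\le\frac{\|X_l-X\|_F^2}{L-1}.$$
Put $\Lambda=L^{-1}\sum_lP\Pi_lX_l$. Then
$$X-\Lambda=P(X-\bar X)+L^{-1}\sum_lP(I-\Pi_l)X_l .$$
The preceding bounds and Lemma 2 give
$$\mathbb E|X-\Lambda|_*^2\le(1+o(1))\ell_h+O(n\rho^2),\qquad\mathbb E\operatorname{rank}\Lambda=O(k/\log^2n).\tag{9}$$

Call the $2k$ sets $z^{-1}(a)\cap S$ and $z^{-1}(a)\setminus S$ *cells*. Averaging $\Lambda$ over each product of two cells does not increase $|X-\Lambda|_*$. The averages form a $k\times2k$ matrix $\Lambda^\circ$, with zeros for empty cells. It has rank at most $\operatorname{rank}\Lambda$ and Frobenius norm at most $n\rho$.

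By the singular value decomposition, $\Lambda^\circ=\rho\Lambda_1\Lambda_2^\top$, where both factors have $\operatorname{rank}\Lambda^\circ$ columns and entries bounded by $n$. Round their entries to multiples of $n^{-4}$. This changes each entry of $\Lambda^\circ$ by $O(\rho/n^2)$, so the first bound in (9) is preserved.

Let $D$ consist of the rounded factors and the cell sizes. Then
$$H(D)=O\big(k(1+\mathbb E\operatorname{rank}\Lambda)\log n\big)=O(n).$$
Given $D$, any $D$-measurable approximation of $q_{ab}$ has mean squared error at least $\sigma_{ab}^2$. The total weight of $q_{ab}=q_{ba}$ in $|\cdot|_*^2$ is at least $r_{ab}$. This proves (8).

These statements depend only on the joint law of $(\omega,W,D)$. Redraw $D$ from its conditional law given $(\omega,W)$, independently of the observations, so that $(W,D)$ is side information. ∎

### 3.4 Conclusion

Fix a block and drop its subscripts. Let $\mu=\mathbb E[q\mid D]$ and $c=v/\sigma^2-1$. Then $0<\mathbb E[q(1-q)\mid D]\le c\sigma^2$, so $c>0$. From $l$ entries of $B$ in the block, estimate $q$ by $(c\mu+\text{their sum})/(c+l)$. Given $D$, the mean squared error is
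$$\frac{c^2\sigma^2+l\,\mathbb E[q(1-q)\mid D]}{(c+l)^2}\le f(l):=\frac{c\sigma^2}{c+l}.$$
If $\sigma=0$, use the estimate $\mu$ and put $f=0$.

Apply (6) with $V=(W,z_S,D)$, for which $H(V\mid Y)=o(k^2)$. Predict each visible pair from the other visible pairs of its block. This gives
$$(1-\varepsilon)^4m\le\ell_h+\mathbb E\sum_{\rm blocks}jf(j-1)+o(vk^2),\tag{10}$$
where $jf(j-1)=0$ if $j=0$.

Next, given $W$, order the pairs with the visible ones first. Predicting a hidden pair from earlier entries only cannot lower its error. Apply (2) to $B$, with $F$ consisting of $W$ and the earlier entries, and with added information $(z,D)$. By the chain rule, the information terms sum to at most $H(z,D)\le n\log k+O(n)$. Hence
$$\ell_h\le2vn\log k+\mathbb E\sum_{\rm blocks}\ \sum_{l=j}^{j+r-1}f(l)+o(vk^2).\tag{11}$$

Fix $\lambda>1$. Add $\lambda$ times (11) to $\lambda-1$ times (8), and substitute in (10). We obtain
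$$(1-o(1))(1-\varepsilon)^4m\le2\lambda vn\log k+\mathbb E\sum_{\rm blocks}\Phi(j,r)+o(vk^2),\tag{12}$$
where
$$\Phi(j,r)=jf(j-1)+\lambda\sum_{l=j}^{j+r-1}f(l)-(\lambda-1)r\sigma^2 .$$

We claim that $\Phi(j,r)\le v\max(1,\psi(\lambda))$. We may assume $\sigma>0$. Since $\Phi(0,0)=0$ and $\Phi(0,r)=\Phi(1,r-1)$, we may also assume $j\ge1$. Put $w=(j-1)/c$ and $u=(j+r-1)/c$. Bounding the sum by an integral and using $f(j-1)\le\sigma^2$ gives
$$\Phi(j,r)\le\sigma^2+c\sigma^2G(w,u),$$
$$G(w,u)=\frac w{1+w}+\lambda\log\frac{1+u}{1+w}-(\lambda-1)(u-w).$$
Now
$$\partial_wG=\frac w{1+w}\Big(\lambda-1-\frac1{1+w}\Big),$$
which can change sign only from negative to positive. So the maximum over $w\in[0,u]$ is at an endpoint. There $G(u,u)\le1$ and $G(0,u)=u-\lambda\phi(u)\le\psi(\lambda)$. As $(1+c)\sigma^2=v$, the claim follows.

There are $k(k+1)/2$ blocks, so (12) gives
$$m\le(1+o(1))(1-\varepsilon)^{-4}\,\frac{vk^2}2\big\{\lambda x+\max(1,\psi(\lambda))\big\}.$$
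By (1), the upper bound in Theorem 1 is proved.

## 4. Lower bounds

Put $p=(1-\varepsilon)\min(\bar\rho,1/2)$ and $v_0=p(1-p)\ge(1-\varepsilon)v$. Consider a prior $\pi$ and write $\theta=p+\Delta$. Let $\mathcal L_\omega$ be the likelihood ratio against independent $\mathrm{Ber}(p)$ entries. Primes now denote a replica given $A$. The Bayes risk is
$$m=\mathbb E\|\Delta\|^2-\mathbb E\langle\Delta,\Delta'\rangle.\tag{13}$$

**Lemma 4.** For every event $\mathcal G$ depending on $(\omega,\omega',A)$,
$$\mathbb P(\mathcal G)\le2\Big(\iint\mathbb E_\omega[1_{\mathcal G}\mathcal L_{\omega'}]\,\pi(d\omega)\,\pi(d\omega')\Big)^{1/2}.$$

*Proof.* Let $\bar{\mathcal L}=\int\mathcal L_\omega\,\pi(d\omega)$. The posterior has density $\mathcal L_{\omega'}/\bar{\mathcal L}$ with respect to $\pi$, and $\mathbb P(\bar{\mathcal L}<s)\le s$. So $\mathbb P(\mathcal G)$ is at most $s$ plus $1/s$ times the double integral. Optimize $s$. ∎

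### 4.1 Blocks with known labels

Consider a known block of $j$ pairs, where $j\rho\to\infty$. Give its value the cosine-squared prior on $[p-\varepsilon p,p+\varepsilon p]$, which has Fisher information $O(\rho^{-2})$. The van Trees inequality [14] bounds the Bayes risk of a scalar below by the reciprocal of the sum of the prior and mean sample Fisher informations. The block therefore contributes at least
$$\frac j{j/((1-\varepsilon)v_0)+O(\rho^{-2})}=(1-\varepsilon-o(1))v_0\tag{14}$$
to $m$. Use $k$ fixed classes of size at least $\lfloor n/k\rfloor$, with independent priors on the off-diagonal blocks. This proves the lower bound in Theorem 1 for $x=0$.

### 4.2 The clustering constant

Let $K\to\infty$ be a power of two with $\log K=o(n\rho)$, and let $\Xi$ be a $K\times K$ Hadamard matrix. Fix a function $0\le\chi\le1$ that vanishes outside $[0,1)$ and equals $1$ on a set of measure at least $1-\varepsilon$.

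Divide each of $[\varepsilon,1)$ and $[0,\varepsilon)$ into $K$ equal intervals. Let $g_a$ and $h_b$, respectively, be the copies of $\chi$ rescaled to these intervals. Define $r$ and $\delta>0$ by
$$r=2(1-\varepsilon)v_0\log K=n\delta^2\varepsilon\int\chi^2 .$$
Then $\delta=o(\rho)$. Let the $\xi_i$ be i.i.d. uniform, and put $\theta_{ij}=F(\xi_i,\xi_j)$, where
$$F(y,y')=p+\delta\sum_{a,b}\Xi_{ab}\big(g_a(y)h_b(y')+g_a(y')h_b(y)\big).$$

Call $i$ *free* if $g_a(\xi_i)=1$ for some $a$, and call this $a$ its label. Reveal the set of free nodes and the positions of all other nodes. This can only lower the Bayes risk. The free labels remain independent and uniform, and each free node gives a separate problem. If its label is $a$, its edges to the nodes $j$ with $\xi_j<\varepsilon$ have means $p+\Delta^a_j$, where
$$\Delta^a_j=\delta\sum_b\Xi_{ab}h_b(\xi_j).$$

By Hoeffding's inequality and $\log K=o(n)$, with probability tending to one,
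$$\langle\Delta^a,\Delta^{a'}\rangle=r1_{\{a=a'\}}+o(r)\quad\text{uniformly in }a,a'.$$
Work on this event. Under label $a$, the variable $\log\mathcal L_a$ has mean $(1+o(1))r/(2v_0)$ and variance $O(\log K)$. So $\mathcal L_a\le K^{1-\varepsilon/2}$ with probability tending to one.

For $\mathcal G=\{a=a',\ \mathcal L_{a'}\le K^{1-\varepsilon/2}\}$, the integral in Lemma 4 is at most $K^{-\varepsilon/2}$. Hence $\mathbb P(a=a')\to0$. By (13), each free node contributes $(1-o(1))r$. A node is free with probability at least $(1-\varepsilon)^2$, so the normalized Bayes risk is at least
$$\big((1-\varepsilon)^4-o(1)\big)\frac{4v\log K}n.\tag{15}$$

For block models, take $\chi=1_{[0,1)}$ and $2K\le k<4K$. This proves the lower bound in Theorem 1 for $x=\infty$.

For Theorem 2(a), take $\chi$ smooth with compact support in $(0,1)$, and
$$K\asymp\big(n\rho/\log^2(n\rho)\big)^{1/(2\alpha)}.$$
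The bumps have disjoint supports, so $(F-p)/\rho$ has Hölder norm $O(\delta K^\alpha/\rho)=o(1)$. Since $p/\rho\le(1-\varepsilon)\min(1,M)$, we have $F/\rho\in\mathcal F_\alpha(M)$ for large $n$. As $\log K\sim\log(n\rho)/(2\alpha)$, (15) is the required lower bound on $R_\alpha^{\rm unif}$.

### 4.3 The case $0<x<\infty$

Fix $t\in(0,1]$ and $u>0$ with $t\phi(u)<x$. Take $\varepsilon$ so small that $t\phi(u)<(1-\varepsilon)x$.

**The prior.** Put $k_0=\lfloor k\sqrt{1-t}\rfloor$ and $K=k-1-k_0\asymp k$. Use the following classes:

- $k_0$ fixed *anchor* classes, each of size $\lfloor\varepsilon n/k\rfloor$;
- $K$ *free* classes, each of size $s=\lfloor(1-\varepsilon)n/K\rfloor$, assigned uniformly at random to a fixed set of $Ks$ free nodes;
- one class for the remaining nodes, with all its probabilities equal to $p$.

Give the off-diagonal anchor–anchor blocks independent priors as in (14). They contribute at least $(1-\varepsilon)v_0(1-t)k^2/2-o(vk^2)$. They are independent of the rest of the problem, so we now omit all anchor–anchor pairs, together with the last class.

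Call $\{a,b\}$ *active* if $a\ne b$ and at least one of the two classes is free. There are $(t+o(1))k^2/2$ active blocks. With $s_a$ the size of class $a$, put
$$Q_{ab}=p+\varsigma_{ab}G_{ab},\qquad\varsigma_{ab}=\sqrt{uv_0/(s_as_b)}=o(\rho).$$
The symmetric matrix $G$ vanishes on inactive blocks. Its active entries are independent standard normal variables conditioned to lie in $[-\tau,\tau]$. Here $\tau\to\infty$ so slowly that $\tau\max\varsigma_{ab}=o(\rho)$ and $\tau^6=o(\log n)$.

Then $\mathbb E\|\Delta\|^2\sim v_0tuk^2/2$ and $\mathbb E\|\Delta\|^4=O(v^2k^4)$. By the standard bound for symmetric matrices with independent centered sub-Gaussian entries [15], $\|G\|_{\rm op}\le C\sqrt k$ with probability tending to one. We will show that
$$\langle\Delta,\Delta'\rangle/(vk^2)\to0\quad\text{in probability}.\tag{16}$$

**Partial likelihoods.** For a set $S$ of free nodes, let $E_S$ be the set of pairs whose endpoints are anchors or members of $S$. Let $\mathcal L_{z,S}$ be the likelihood ratio of these entries, with labels $z$ and with $G$ integrated out. Put $\bar q=|S|/(Ks)$. We claim that, with probability tending to one, for all $S$ simultaneously,
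$$\log\mathcal L_{z,S}\le T_S:=\bar q\,t\phi(u)k^2/4+o(k^2),\tag{17}$$
where the error term is deterministic and does not depend on $S$.

Given $z$, the left side is a sum of independent terms, one per active block. Suppose that a block has $j$ pairs in $E_S$. Put
$$w=\frac{uj}{s_as_b}\in[0,u],\qquad\zeta=\frac{\varsigma_{ab}}{v_0}\sum(A_e-p),$$
with the sum over those pairs. By Taylor expansion, the log likelihood ratio at $G_{ab}=g$ is
$$(1+o(1))\zeta g-(1+o(1))wg^2/2,$$
uniformly in $|g|\le\tau$. Gaussian integration bounds the block's term above by
$$\frac{\zeta^2}{2(1+w)}-\frac12\log(1+w)+o(1)(1+\zeta^2).$$

Given $G_{ab}$, the variable $\zeta$ has mean $wG_{ab}$ and variance $(1+o(1))w$. So $\mathbb E\zeta^2=w(1+w)+o(1)$, and the block's term has mean at most $\phi(w)/2+o(1)$.

Write $q_a=|S\cap z^{-1}(a)|/s$ for free classes, and $q_a=1$ for anchors. By convexity, $\phi(w)=\phi(uq_aq_b)\le q_aq_b\phi(u)$. Also
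$$\sum_{\rm active}q_aq_b\le\bar q\,(k_0K+K^2/2)=\bar q\,tk^2/2+o(k^2).$$
This gives (17) in expectation.

By Bernstein's inequality, $\zeta$ has bounded subexponential norm. Each block's term is at most $2\tau|\zeta|+u\tau^2$ in absolute value, so its subexponential norm is $O(\tau^2)$. Applying Bernstein's inequality to the sum, a deviation of $k^2/\tau$ has probability at most $2\exp(-ck^2/\tau^6)=o(2^{-n})$. A union bound proves (17).

The same statement holds for $z'$, because $(\omega',A)$ and $(\omega,A)$ have the same law.

**Overlaps.** For a node set $I$, define the matrix $O_I$ by
$$(O_I)_{ab}=\frac{\#\{i\in I:z_i=a,\ z_i'=b\}}{\sqrt{s_as_b}}.$$
Its entries lie in $[0,1]$ and sum to at most $k$. For node sets $I,J$,
$$\sum_{i\in I,\,j\in J}\Delta_{ij}\Delta'_{ij}=uv_0\operatorname{tr}(GO_JG'O_I^\top).$$
Apply this with $J$ the set of all nodes, and with $J=I$. If both $G$ and $G'$ have operator norm at most $C\sqrt k$, we get
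$$\Big|\sum_{e\cap I\ne\emptyset}\Delta_e\Delta_e'\Big|\le C'vk^{3/2}\|O_I\|_F.\tag{18}$$

Put $\eta=1/\log n$. Let $S(z,z')$ be the set of free nodes whose $z$-class and $z'$-class share at least $\eta s$ nodes. Write $S=S(z,z')$, and let $I$ be the set of the other free nodes. Then
$$\|O_I\|_F^2\le\eta k,\qquad\|O_S\|_F^2\le|S|/s.\tag{19}$$

For independent draws from the prior and any fixed $S$,
$$\pi^{\otimes2}\{S(z,z')=S\}\le K^{-|S|}e^{o(k^2)}.\tag{20}$$
To see this, fix $z$. For each of its free classes, list the at most $1/\eta$ classes of $z'$ that share at least $\eta s$ nodes with it. There are at most $(K+1)^{K/\eta}$ choices of lists. Given the lists, there are at most $\eta^{-|S|}K^{Ks-|S|}$ choices of $z'$. The number of balanced labelings is at least $K^{Ks}/(n+1)^K$. Since $k^2\asymp n\log n$, (20) follows.

**Proof of (16).** Fix $\beta>0$. Let $\mathcal G$ be the event that $S=S(z,z')$ has at least $\beta n$ elements, both operator norm bounds hold, and $\log\mathcal L_{z',S}\le T_S$.

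Split $\mathcal L_{\omega'}$ into its factors on $E_S$ and off $E_S$. Given $\omega$ and $\omega'$, the second factor is independent of the first and of $\mathcal G$. When the operator norm bounds hold, (18) and (19) show that its expectation under $\omega$ is
$$\prod_{e\notin E_S}(1+\Delta_e\Delta'_e/v_0)\le e^{o(k^2)}.$$
Integrating the first factor over $G'$ gives $\mathcal L_{z',S}$, which is at most $e^{T_S}$ on $\mathcal G$. By (20), the integral in Lemma 4 is at most
$$\sum_{|S|\ge\beta n}\exp\Big(-\frac{\bar qk^2}4\big[(1-\varepsilon)x-t\phi(u)\big]+o(k^2)\Big).$$
This tends to zero, because there are at most $2^n=e^{o(k^2)}$ terms.

Hence $|S(z,z')|/n\to0$ in probability. Now apply (18) to the set of all free nodes, and use (19). This proves (16).

The fourth moment bound gives uniform integrability, so $\mathbb E\langle\Delta,\Delta'\rangle=o(vk^2)$. Using (13) and restoring the anchor–anchor blocks, the total Bayes risk is at least
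$$\big((1-\varepsilon)^2-o(1)\big)\frac{vk^2}2(1-t+tu).$$
Let $\varepsilon\to0$ and optimize by (1). This completes the proof of Theorem 1. ∎

## 5. Upper bounds for smooth graphons

Put $N=n\rho$. Partition $[0,1]$ into $k$ equal bins, with $k$ chosen below. For Theorem 2(a) we must show that $m\le(1+O(\varepsilon)+o(1))\,vn\log N/\alpha$, with an absolute constant, or one depending only on $\alpha$, in the term $O(\varepsilon)$.

### 5.1 Theorem 2(a) for $\alpha\le1$

Let $z_i$ be the bin of $\xi_i$. Within a block, $\theta$ varies by $O(\rho k^{-\alpha})$. The estimate (3) therefore gives
$$\ell(A^\varepsilon,z)=O(\rho k^2+n^2\rho^2k^{-2\alpha}).$$
Take $k=\lceil b_n(N/\log N)^{1/(2\alpha)}\rceil$, where $b_n\to\infty$ sufficiently slowly. The hypothesis gives $(N/\log N)^{1/\alpha}=o(n\log N)$, so both terms are $o(\rho n\log N)$. Also
$$H(z)\le n\log k\sim\frac{n\log N}{2\alpha}.$$
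Lemma 1 with $s=\varepsilon$ proves the claim.

### 5.2 Theorem 2(a) for $\alpha>1$

Take $k=\lceil N^{1/(2\alpha)}\rceil$. Round $\xi_i$ to a point $y_i$ on a grid of mesh $1/\lceil\sqrt N\rceil$, and let $z_i$ be the bin of $y_i$.

On each product of two bins, intersected with the triangle below the diagonal, replace $f$ by a Taylor polynomial of degree $\lfloor\alpha\rfloor$. Its coefficients are bounded; round them to multiples of $1/N$. Extend by symmetry and multiply by $\rho$. The resulting function $g$ satisfies
$$|\theta_{ij}-g(y_i,y_j)|\le C\rho/\sqrt N,\qquad H(g)=O(k^2\log N)=O(n).$$

Let $S$ contain each node independently with probability $\varepsilon$. Let $W$ consist of $z$, $g$, the multiset $\{y_1,\dots,y_n\}$, the set $S$, and $(y_j)_{j\in S}$. The multiset has entropy $O(\sqrt N\log n)$, so
$$H(W)\le n\log k+\varepsilon n\log N+O(n).$$

We construct an estimator based on $(A^\varepsilon,W)$ with
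$$\mathbb E\|\hat\theta-\theta\|^2=O(\rho n\log\log N).\tag{21}$$
By conditioning on the erasure of each $e$, the quantity $\ell(A^\varepsilon,W)$ is at most $(1-\varepsilon)^{-1}$ times this risk. Lemma 1 then proves the claim.

**A packing bound.** The pseudometric
$$d(x,x')^2=\sum_j\big(g(x,y_j)-g(x',y_j)\big)^2$$
depends only on $g$ and the multiset. In each bin, fix a maximal $\sqrt\rho$-separated set of grid points, called its net. We claim that, for $R\ge1$ and $x_0$ in a net, that net has at most
$$CR^C\log N\tag{22}$$
points within distance $R\sqrt\rho$ of $x_0$. The proof must allow for a kink of $f$ on the diagonal.

Put $c_x=(1,x,\dots,x^{\lfloor\alpha\rfloor})$. There are vectors $a_j,b_j$ of length $O(\rho)$ such that, for $x$ in the bin,
$$g(x,y_j)-g(x_0,y_j)=\begin{cases}\langle c_x,a_j\rangle,&y_j\le x,\\ \langle c_x,b_j\rangle,&y_j>x.\end{cases}$$
The matrices
$$G_x=\rho I+\sum_{y_j\le x}a_ja_j^\top,\qquad G_x'=\rho I+\sum_{y_j>x}b_jb_j^\top$$
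are monotone in $x$, and their log determinants vary by $O(\log N)$. Fix a small constant $\kappa>0$. Split the bin into $O(R^2\log N)$ groups, on each of which both log determinants vary by at most $\kappa/R^2$. By monotonicity, within a group each of the two quadratic forms changes by a factor of at most $e^{\kappa/R^2}$.

For $x$ in the ball, $c_x^\top(G_x+G_x')c_x\le CR^2\rho$. Take net points $x<x'$ in the ball and in the same group. The indices with $x<y_j\le x'$ contribute to $d(x,x')^2$ at most
$$2c_x^\top(G'_x-G'_{x'})c_x+2c_{x'}^\top(G_{x'}-G_x)c_{x'}\le C\kappa\rho\le\rho/2 .$$
The other indices contribute at most $2\|c_x-c_{x'}\|_G^2$, where $\|\cdot\|_G$ is the norm defined by $G_{x_1}+G'_{x_1}$ at a fixed point $x_1$ of the group.

In this norm, the vectors $c_x$ are therefore $\sqrt\rho/2$-separated and have length $O(R\sqrt\rho)$. A volume bound allows at most $(CR)^{\lfloor\alpha\rfloor+1}$ of them per group. This proves (22).

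**Estimating one position.** Let $\hat x_i$ minimize
$$\sum_j(A_{ij}-g(x,y_j))^2$$
over $x$ in the net of bin $z_i$. The sum runs over those $j\in S\setminus\{i\}$ for which $A_{ij}$ is retained. Given $\omega$, each $j\ne i$ is included independently with probability $\varepsilon^2$.

Choose a net point $x_0$ with $d(x_0,y_i)\le\sqrt\rho$. Then $\sum_{j\ne i}(\theta_{ij}-g(x_0,y_j))^2=O(\rho)$. Suppose that $d=d(x,x_0)\ge C\sqrt\rho$, with $C$ large. The criterion at $x$ minus the criterion at $x_0$ is a sum of independent terms bounded by $O(\rho)$. It has mean at least $\varepsilon^2d^2/2$ and variance $O(\rho d^2)$. Bernstein's inequality gives
$$\mathbb P_\omega(\hat x_i=x)\le e^{-cd^2/\rho}.$$
Summing over dyadic shells with (22), we get
$$\mathbb P_\omega\big(d(\hat x_i,x_0)>R\sqrt\rho\big)\le Ce^{-c'R^2}\log N .$$
Hence $\mathbb E\,d(\hat x_i,y_i)^2=O(\rho\log\log N)$.

**Estimating the matrix.** Let $\hat y$ minimize $\sum_id(\hat y_i,\hat x_i)^2$ among rearrangements of the known multiset. Since $y$ is one such rearrangement,
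$$\sum_id(\hat y_i,y_i)^2\le4\sum_id(\hat x_i,y_i)^2 .$$
Change one argument of $g$ at a time. By symmetry of $g$ and equality of the two multisets,
$$\sum_{i,j}\big(g(\hat y_i,\hat y_j)-g(y_i,y_j)\big)^2\le4\sum_id(\hat y_i,y_i)^2 .$$
So $\hat\theta_{ij}=g(\hat y_i,\hat y_j)$ satisfies (21). Together with Section 4.2, this proves Theorem 2(a). ∎

### 5.3 Theorem 2(b)

Rounding $\xi$ to a grid of mesh about $n^{-4/\alpha}$ changes each $\theta_e$ by $O(n^{-4})$. It changes the law of $A$ by $O(n^{-2})$ in total variation, and hence the normalized risk by $O(n^{-2})$. We may therefore assume that $H(\xi)=O(n\log n)$.

Inequality (6) did not use the block structure. Apply it with $V=\xi$. By (5) and the convexity of $\mathcal F_\alpha(M)$, the array $\vartheta$ is generated by a graphon in $\mathcal F_\alpha(M)$. Thus
$$\mathbb E\|\vartheta-\mathbb E[\vartheta\mid B,\xi]\|^2\le n^2R_\alpha^{\rm known}/2 .$$

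It remains to bound the cost of omitting $B_e$ when estimating $\vartheta_e$. Put $V_e=\operatorname{Var}(\vartheta_e\mid B_{-e},\xi)$. The variable $B_e$ is binary, and its conditional covariance with $\vartheta_e$ is $V_e$. The cost is therefore
$$\mathbb E\,\frac{V_e^2}{\operatorname{Var}(B_e\mid B_{-e},\xi)}\le C\,\mathbb EV_e^2,$$
since $\vartheta_e$ is bounded away from $0$ and $1$.

By Jensen's inequality, $\mathbb EV_e^2$ is at most the fourth moment of the error of any predictor based on $(B_{-e},\xi)$. Use (3) with $k$ bins. In a block of $r$ pairs, this fourth moment is $O(r^{-2}+k^{-4\alpha})$. The total cost is thus $O(k^2+n^2k^{-4\alpha})$. Taking $k=\lceil n^{1/(1+2\alpha)}\rceil$ gives
$$R_\alpha\le(1-\varepsilon)^{-4}R_\alpha^{\rm known}+O\Big(\frac{\log n}n+n^{-4\alpha/(1+2\alpha)}\Big).$$
By [1, Theorem 1.2], $R_\alpha\asymp n^{-2\alpha/(1+\alpha)}$, so the error term is $o(R_\alpha)$. Since $R_\alpha^{\rm known}\le R_\alpha$, letting $\varepsilon\to0$ finishes the proof. ∎
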